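\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{imported}[theorem]{Imported Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\bbC}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\range}{range}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\cond}{cond}
\DeclareMathOperator{\diag}{diag}

\title{Backward error beyond linear systems:\\ Every matrix function from $\cO_\eps(\log n)$ matrix-vector products}
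\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Any $n\times n$ linear system can be solved to backward error $\eps$ with $\cO(\log(n)/\eps)$ matrix-vector products, although smoothed analysis and deterministic algorithms both need $\Omega(n)$. We show that this phenomenon extends to every matrix function. Given any matrix $A$ and vector $b$, our randomized algorithm uses $\widetilde\cO(\eps^{-5})\log n$ products with $A$ and $A^*$. It finds a perturbation $\Delta$ with $\norm\Delta\le\eps\norm A$, together with an invariant subspace of $A+\Delta$ that contains $b$ and has dimension $\widetilde\cO(\eps^{-2})$. This yields $f(A+\Delta)b$ exactly, for all functions $f$ at once, with no assumption on the spectrum, conditioning or normality of $A$. The dimension is optimal up to logarithmic factors. The factor $\log n$ is also necessary: we prove that linear systems alone require $\Omega(\log(n)/\eps)$ products when $n\ge\eps^{-3}$, matching the known upper bound. For Hermitian matrices, $\cO(1/\eps)$ deterministic products suffice for all functions.
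\end{abstract}

\section{Introduction}

An algorithm has small \emph{backward error} if it returns the exact answer to a nearby problem. This has long been the standard of accuracy in numerical linear algebra, and it has recently turned out to be a source of speed. Derezi\'nski, Nakatsukasa and Rebrova \cite{DNR} showed that any $n\times n$ linear system can be solved to backward error $\eps$ with $\cO(\log(n)/\eps)$ matrix-vector products, whatever its condition number. Derezi\'nski, Mahoney, Meyer and Musco \cite{DMMM} then showed that such a result needs both randomness and adaptivity. If the algorithm is deterministic, or if the perturbation is drawn independently of the input as in smoothed analysis \cite{ST}, then $\Omega(n)$ products are required. They asked which natural problems are much easier in backward error than smoothed analysis predicts, and gave linear systems as a first example.

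Linear systems are a forgiving example. Their backward error has a closed formula, a rank-one perturbation is always optimal, and a large multiple of any approximate null vector is an acceptable solution. These shortcuts are not available for the more general task of evaluating $f(A)b$, which includes matrix exponentials, square roots and spectral projections \cite{Hig}. One could write $f(A)b$ as a Cauchy integral and solve each shifted system to small backward error. But every shift would then come with its own perturbation, and the sum need not equal $f(A+\Delta)b$ for a small $\Delta$. Existing backward error analyses treat particular functions. The method of \cite{AH} for $e^{tA}b$, for instance, has a cost that grows with $t$. For general $f$ and non-normal $A$, we know of no earlier bound better than reading the whole matrix.

We study a strong form of the problem, in which one perturbation must serve all functions. Norms are spectral, and we normalize so that $\norm A\le1$ and $\norm b=1$.

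\begin{definition}
An \emph{$\eps$-model of order $d$} for $(A,b)$ is a pair $Q\in\bbC^{n\times d}$, $H\in\bbC^{d\times d}$ such that
\[
Q^*Q=I,\qquad b\in\range(Q),\qquad \norm{AQ-QH}\le\eps .
\]
\end{definition}

Given a model, put $\Delta=(QH-AQ)Q^*$. Then $\norm\Delta\le\eps$ and $(A+\Delta)Q=QH$. Therefore
\begin{equation}\label{eq:all-f}
f(A+\Delta)\,b=Q\,f(H)\,Q^*b\qquad\text{for every $f$ defined on the spectrum of $H$.}
\end{equation}
In other words, the Arnoldi process for $(A+\Delta,b)$ terminates within $d$ steps.

Does every pair $(A,b)$ have a model of small order? Can one be found without reading $A$? And is the logarithm of the dimension, which already appears for linear systems, really needed?

\section{Our Contributions}

We work in the matrix-vector product model, where an algorithm accesses $A$ through \emph{matvecs} $x\mapsto Ax$ and $x\mapsto A^*x$. Arithmetic is exact and scalars are complex, so a real matrix may receive a complex perturbation. The normalization of $A$ is harmless, since the randomized power method estimates $\norm A$ within a factor of two in $\cO(\log n)$ matvecs. Our findings are as follows.

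\paragraph{1. Every matrix function is easy in backward error.}
For fixed $\eps$, a model of constant order can be found with $\cO(\log n)$ matvecs. The exponential advantage of adaptive random perturbations therefore holds for all matrix functions simultaneously.

\paragraph{2. Hermitian matrices need no randomness.}
For Hermitian $A$, all functions together have the same matvec complexity as one linear system, namely $\Theta(1/\eps)$.

\paragraph{3. The logarithm is necessary.}
The randomized complexity of solving a general linear system to backward error $\eps$ is $\Theta(\log(n)/\eps)$ for $n\ge\eps^{-3}$. The order of our models is also nearly optimal.

\subsection{Contribution 1: All functions of a general matrix}

\begin{theorem}[Small models from few matvecs]\label{thm:main}
Let $n\ge2$ and $\eps\in(0,1/2)$. There is a randomized algorithm that, for any $A\in\bbC^{n\times n}$ with $\norm A\le1$ and any unit vector $b$, uses
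\[
\cO\bigl(\eps^{-5}\log^3(1/\eps)\,\log n\bigr)
\]
matvecs and, with probability at least $0.9$, returns an $\eps$-model of order $\cO(\eps^{-2}\log(1/\eps))$. Its other work consists of $n\log(n)\,\mathrm{poly}(1/\eps)$ arithmetic operations and $\mathrm{poly}(1/\eps)$ eigenvalue and singular value decompositions of matrices of order $\mathrm{poly}(1/\eps)$.
\end{theorem}

By \eqref{eq:all-f}, a single nearby matrix accounts for the solutions of $(A-zI)x=b$ at all shifts $z$, for $e^{tA}b$ at all times $t$, and for the sign, square root and logarithm of $A$ applied to $b$. An arbitrarily small change of $H$ makes its eigenvalues distinct and moves them off any prescribed poles or branch cuts. It also expresses $b$ as a sum of $\widetilde\cO(\eps^{-2})$ exact eigenvectors of the nearby matrix. For dense $A$ and fixed $\eps$, the total cost is $\cO(n^2\log n)$.

The same guarantee is available for a sequence of vectors that may depend on earlier answers, as in inverse iteration or rational Krylov methods.

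\begin{corollary}[One perturbation for many queries]\label{cor:online}
Any $p$ adaptively chosen requests $(f_i,b_i)$ can be answered online by $f_i(A+\Delta)b_i$, for a single $\Delta$ with $\norm\Delta\le\eps$, using $\mathrm{poly}(p/\eps)\log n$ matvecs in expectation.
\end{corollary}

Both statements are proved in Section~\ref{sec:general}. We do not know the optimal power of $1/\eps$ in the matvec count of Theorem~\ref{thm:main}.

\subsection{Contribution 2: All functions of a Hermitian matrix}

\begin{theorem}[Deterministic models for Hermitian matrices]\label{thm:herm}
If $A$ is Hermitian, then $\cO(1/\eps)$ Lanczos steps determine an $\eps$-model for $(A,b)$, and \eqref{eq:all-f} holds with a Hermitian $\Delta$ of norm at most $\eps$.
\end{theorem}

The case $f(z)=1/z$, with an explicit constant and a matching lower bound, is due to \cite{DMMM}. Theorem~\ref{thm:herm} is a short consequence of the optimal form of Lin's theorem on almost commuting matrices \cite{KS}. The connection between that theorem and almost invariant subspaces of tridiagonal matrices goes back to Davidson \cite{Dav}, and Hastings \cite{Has} treated the tridiagonal case with a small loss in the rate. We give the proof in Section~\ref{sec:herm}. Here we bound only the number of matvecs, and not the cost of processing the Lanczos matrix.

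\subsection{Contribution 3: Lower bounds}

The results of \cite{DMMM,DNR} place the randomized complexity of general linear systems between $1/\eps$ and $\log(n)/\eps$. We close this gap.

\begin{theorem}[The logarithm is necessary]\label{thm:log}
Let $\eps$ be sufficiently small and let $n\ge\eps^{-3}$. There is a distribution on invertible $n\times n$ systems $Ax=b$ with $\norm A=1$ on which any algorithm using at most $\log(n)/(50\eps)$ matvecs attains backward error $\eps$ with probability at most $1/10$. This holds over both $\mathbb R$ and $\bbC$.
\end{theorem}

An $\eps$-model solves the linear system. Indeed, if $H'$ is invertible and $\norm{H'-H}\le\eps$, then $x=Q(H')^{-1}Q^*b$ satisfies $\norm{Ax-b}\le2\eps\norm x$. So the dependence on $n$ in Theorem~\ref{thm:main} is optimal. The order of the model is optimal up to a factor $\log^2(1/\eps)$.

\begin{theorem}[Models cannot be much smaller]\label{thm:order}
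For every sufficiently small $\eps$, there are a diagonal matrix $A$ with $\norm A\le1$ and a unit vector $b$ whose $\eps$-models all have order $\Omega(\eps^{-2}/\log(1/\eps))$.
\end{theorem}

These two theorems are proved in Section~\ref{sec:lower}.

\section{Preliminaries}

We write $f\lesssim g$ for $f=\cO(g)$, and $\widetilde\cO$ hides powers of $\log(1/\eps)$. We abbreviate $A-zI$ to $A-z$. The Chebyshev polynomial of degree $q$ is $\mathrm T_q$. Unless stated otherwise, a Gaussian matrix has independent standard complex Gaussian entries. As usual, $f(B)b$ is defined by Hermite interpolation of $f$ at the roots of the minimal polynomial of $b$ with respect to $B$. The backward error of $x$ for the system $Ax=b$ is $\norm{Ax-b}/(\norm A\norm x)$.

The orthogonal projector onto a subspace $\cV$ is $P_\cV$, and the \emph{residual} of $\cV$ is
\[
\res(A,\cV)=\norm{(I-P_\cV)AP_\cV}.
\]
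If $b\in\cV$ and $Q$ is an orthonormal basis of $\cV$, then $(Q,Q^*AQ)$ is a model with error $\res(A,\cV)$. We use the following standard facts.

\begin{fact}\label{fact}
\begin{enumerate}
\item[(a)] $|\res(A,\cV)-\res(A,\cV')|\le2\norm A\norm{P_\cV-P_{\cV'}}$.
\item[(b)] If $\norm b=1$ and $\dist(b,\cV)=\delta<1$, then $\cV'=\Span(b)\oplus(\cV\cap b^\perp)$ has the same dimension as $\cV$, and $\norm{P_\cV-P_{\cV'}}=\delta$.
\item[(c)] Suppose the nonzero singular values of $X$ are at least $\sigma$, and $\norm{\widetilde X-X}\le\delta\le\sigma/4$. The left singular vectors of $\widetilde X$ with singular values above $\sigma/2$ span a subspace whose projector is within $2\delta/\sigma$ of $P_{\range(X)}$.
\item[(d)] If $G$ is an $r\times r$ Gaussian matrix and $F$ is fixed, then $\mathbb P[\sigma_{\min}(F+G)\le u]\le r^2u^2$.
\end{enumerate}
\end{fact}

For (d), note that on this event some column lies within $\sqrt r\,u$ of the span of the others, which for each column has probability at most $ru^2$.

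We import two theorems. The first follows from \cite[Theorem 1.5 and Lemma 3.1]{BKMS} by Markov's inequality and the standard bound on the norm of a Gaussian matrix.

\begin{imported}[Gaussian regularization \cite{BKMS}]\label{imp:bkms}
Let $H\in\bbC^{d\times d}$ with $\norm H\le2$, and let $\delta\in(0,1)$. Let $E$ be a Gaussian matrix multiplied by $c\delta/\sqrt d$, for a small universal constant $c$. With probability at least $0.99$, we have $\norm E\le\delta$ and $H+E=S\Lambda S^{-1}$, where $\Lambda$ is diagonal and $S$ has unit columns and $\cond(S)\lesssim d^{3/2}/\delta$.
\end{imported}

\begin{imported}[Almost commuting matrices \cite{KS}]\label{imp:ks}
For any Hermitian matrices $X,Y$ there are commuting Hermitian matrices $X',Y'$ with $\norm{X-X'}+\norm{Y-Y'}\lesssim\norm{XY-YX}^{1/2}$. The constant does not depend on the dimension or on $X$ and $Y$.
\end{imported}

\section{Technical overview}

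\paragraph{The obstruction.}
Let $A$ be the shift, with $Ae_i=e_{i+1}$ and $Ae_n=0$, and let $b=e_1$. Every subspace $\cV$ that contains $e_1$ and is orthogonal to $e_n$ has residual $1$. This is because $e_1$ is orthogonal to the range of $A$, so $P_\cV A$ annihilates some unit vector of $\cV$. A good model must therefore involve $e_n$, which no short Krylov sequence from $b$ reaches.

This is Halmos's argument that the unilateral shift is not quasitriangular \cite{Hal}. Apostol, Foia\c s and Voiculescu \cite{AFV} proved that, on Hilbert space, the Fredholm index is the only obstruction of this kind. We borrow one idea from their theory: approximate eigenvectors of high multiplicity behave like a normal direct summand, and such a summand can absorb the orbit of $b$. We need a version of this that is quantitative and uses only a few matvecs.

\paragraph{Rich and lean cells.}
Tile the plane with square cells of side $h\asymp\eps$. Roughly speaking, a cell with center $\lambda$ is \emph{rich} if $A-\lambda$ has at least $\mu\approx h^{-2}$ singular values of size $\cO(h)$, and \emph{lean} otherwise. In a rich cell we can find many approximate eigenvectors. In a lean cell we can find \emph{all} the small left and right singular vectors. A random perturbation supported on these vectors then gives a matrix $M$ whose resolvent is polynomially bounded, and computable, on the boundary of every lean cell. Only this first search costs a factor $\log n$.

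\paragraph{Gluing.}
We cannot evaluate the resolvent between two rich cells, so we cannot split $b$ into spectral pieces there. Instead, we assign a polynomial $g_k$ to each rich cell, and integrate $g_k(z)(z-M)^{-1}b$ only along the edges that the cell shares with lean cells. The resulting map intertwines $M$ with multiplication by $z$, up to a multiple of $b$. By Cauchy's theorem, that multiple depends only on the jumps $g_k-g_{k'}$ between neighboring rich cells. We record the polynomials and their jumps in extra, virtual coordinates, and give the jumps much more weight. The error is then small relative to the norm of the vector. This produces an approximately invariant subspace of $M\oplus Y$, where $Y$ is nearly diagonal with entries at the centers of rich cells.

\paragraph{Removing the virtual coordinates.}
We would like to replace each virtual coordinate by an approximate eigenvector orthogonal to everything built so far. There is a circularity here: the lean cells can contribute far more than $\mu$ dimensions, however we choose $\mu$. We break it by first compressing the subspace to dimension $\cO(h^{-2}\log(1/h))$. That dimension is less than $\mu$, so the replacement is possible.

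\paragraph{The lower bound.}
For Theorem~\ref{thm:log}, we hide one tiny singular value in a randomly rotated matrix and take $b$ close to its left singular vector. Any backward error solution must correlate with the right singular vector. That correlation starts near $n^{-1/2}$ and grows by a factor of only $1+\cO(\eps)$ per matvec.

\section{Upper bound for general matrices}\label{sec:general}

Let $h$ be the reciprocal of a sufficiently large integer. We construct a $125h$-model, and then take $h\asymp\eps$. A quantity is \emph{polynomially bounded} if it is at most $h^{-C}$ for a universal constant $C$. Set
\[
N=16h^{-2},\qquad s=12h,\qquad \mu=\lceil h^{-2}\log^2(1/h)\rceil .
\]
Tile the square $[-2,2]^2\subset\bbC$ with $N$ closed square cells of side $h$. Cell $k$ has center $\lambda_k$. Any matrix $M$ with $\norm{M-A}\le h$ satisfies $\norm{M-z}\le4$ throughout the square. We assume $n>\mu$ until Section~\ref{sec:finish}.

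\subsection{Classifying the cells}

Let $\cY_k^0$ and $\cZ_k^0$ be the spans of the left and right singular vectors of $A-\lambda_k$ with singular values at most $s$. The next lemma uses the standard analysis of a filtered Gaussian block; compare \cite{HMT}.

\begin{lemma}[Rich or lean]\label{lem:classify}
With $\cO(N\mu h^{-1}\log n)$ matvecs, we can label each cell rich or lean and compute subspaces $\cY_k,\cZ_k$ of dimension at most $\mu$, so that the following holds with probability at least $0.99$.
\begin{itemize}
\item If cell $k$ is rich, then $\dim\cZ_k=\mu$ and $\norm{(A-\lambda_k)x}\le8s\norm x$ for all $x\in\cZ_k$.
\item If cell $k$ is lean, then every unit vector of $\cY_k^0$ is within $h/10$ of $\cY_k$, and every unit vector of $\cZ_k^0$ is within $h/10$ of $\cZ_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a cell and put $B=A-\lambda_k$. Draw an $n\times\mu$ Gaussian matrix $\Omega$. Let $V_1$ contain the right singular vectors for the $\mu$ smallest singular values of $B$. By Fact~\ref{fact}(d) and Markov's inequality, there is $\beta=n^{\cO(1)}$ such that $\norm{\Omega(V_1^*\Omega)^{-1}}\le\beta$ with probability at least $1-1/(200N)$. On this event, $\range(\Omega)$ consists of the vectors $v+v'$ with $v\in\range(V_1)$, where $v'$ depends linearly on $v$, is orthogonal to $\range(V_1)$, and has $\norm{v'}\le\beta\norm v$.

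Define
\[
p(y)=\mathrm T_q\Bigl(1+2\,\frac{16s^2-y}{16-16s^2}\Bigr).
\]
Then $|p|\le1$ on $[16s^2,16]$, and $p$ decreases to $1$ on $[0,16s^2]$. The identity $\mathrm T_q(1+2u)=\cosh(2q\operatorname{arcsinh}\sqrt u)$ shows that some $q\lesssim h^{-1}\log n$ gives
\[
p(4s^2)\ge\beta/h,\qquad p(s^2)\ge10\beta\,p(4s^2)/h .
\]
Put $\cZ_k=\range(p(B^*B)\Omega)$. Define $\cY_k$ in the same way from $B^*$. Label the cell rich if $\cZ_k$ passes the test in the first item, and lean otherwise.

Suppose that the $\mu$th smallest singular value of $B$ is at most $2s$. A vector $x=p(B^*B)(v+v')$ has norm at least $p(4s^2)\norm v$, so $\dim\cZ_k=\mu$. Its component along the singular values above $4s$ has norm at most $\beta\norm v\le h\norm x$. Hence $\norm{Bx}\le(4s+4h)\norm x\le8s\norm x$, and the cell is labeled rich.

In a lean cell, therefore, the $\mu$th smallest singular value exceeds $2s$, and $\cZ_k^0\subseteq\range(V_1)$. Given a unit vector $u\in\cZ_k^0$, choose $v\in\cZ_k^0$ with $p(B^*B)v=u$. The vector $u+p(B^*B)v'$ lies in $\cZ_k$, and
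\[
\norm{p(B^*B)v'}\le p(4s^2)\,\beta/p(s^2)\le h/10 .
\]
The argument for $\cY_k$ is the same, and a union bound over the cells finishes the proof.
\end{proof}

We condition on the conclusion of this lemma. A rich cell has $|\lambda_k|\le1+8s$. In particular, every cell touching the boundary of $[-2,2]^2$ is lean.

\subsection{Bounding the resolvent around lean cells}

Let $W$ be an orthonormal basis for the sum of the spaces $\cY_k$ and $\cZ_k$ over all lean cells. It has at most $2\mu N$ columns. Draw a square Gaussian matrix $G$, and define
\[
M=A+\gamma WGW^*,\qquad \gamma=\frac h{20\mu N},\qquad R(z)=(z-M)^{-1}.
\]
A matvec with $M$ costs one matvec with $A$. The next proof applies the small-ball argument of smoothed analysis \cite{SST} to a Schur complement whose size is independent of $n$.

\begin{lemma}[Resolvent bound]\label{lem:resolvent}
There is a polynomially bounded $K\ge1$ such that, with probability at least $0.98$, we have $\norm{M-A}\le h$ and $\norm{R(z)}\le K$ on the boundary of every lean cell.
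\end{lemma}

\begin{proof}
By Markov's inequality for $\norm G_{\rm F}^2$, the event $\mathcal E=\{\norm{M-A}\le h\}$ has probability at least $0.99$. Fix a lean cell $k$ and a point $z$ in it. Let $\cY'=P_{\cY_k}\cY_k^0$ and $\cZ'=P_{\cZ_k}\cZ_k^0$. These are subspaces of $\range(W)$ with a common dimension $r\le\mu$. Their projectors are within $h/10$ of those of $\cY_k^0$ and $\cZ_k^0$.

Write $M-z$ in blocks $M_{ij}$, as a map from $\cZ'\oplus\cZ'^\perp$ to $\cY'\oplus\cY'^\perp$. On $\mathcal E$, every unit vector $x\perp\cZ'$ satisfies
\[
\norm{M_{22}x}\ge\norm{(I-P_{\cY_k^0})(A-\lambda_k)x}-0.4h-2h\ge s(1-h/10)-2.4h\ge s/2 .
\]
So on $\mathcal E$, block elimination gives
\[
\norm{R(z)}\le(1+8/s)^2\max\{\norm{S^{-1}},2/s\},\qquad S=M_{11}-M_{12}M_{22}^{-1}M_{21}.
\]
By unitary invariance, $M_{11}$ is a fixed matrix plus $\gamma$ times an $r\times r$ Gaussian matrix that is independent of the other three blocks. Conditioning on those blocks and applying Fact~\ref{fact}(d), we get, for $K$ above a constant multiple of $s^{-3}$,
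\[
\mathbb P\bigl[\mathcal E\text{ and }\sigma_{\min}(M-z)\le2/K\bigr]\lesssim\Bigl(\frac\mu{\gamma s^2K}\Bigr)^2 .
\]
Take a union bound over a $1/K$-net of the boundaries of the lean cells, which has $\cO(NK)$ points. The total probability is $\cO(N\mu^2\gamma^{-2}s^{-4}/K)$, which is below $0.01$ for a polynomially bounded $K$. Finally, $\sigma_{\min}(M-z)$ is $1$-Lipschitz in $z$.
\end{proof}

We condition on this conclusion too. For each lean cell, let $\Pi_k=\frac1{2\pi i}\oint R(z)\,dz$ be the spectral projector of $M$ for that cell. Put
\[
\cU=\sum_{k\text{ lean}}\range(\Pi_k).
\]
This subspace is exactly invariant under $M$.

\subsection{Computing on lean cells}

\begin{lemma}[Solving around lean cells]\label{lem:solve}
Fix a constant $c\ge1$. With $\cO(h^{-5}\log^4(1/h))$ matvecs, we can compute a subspace $\cS$ of polynomially bounded dimension, together with the action of $M$ on $\cS$. With no further matvecs, we can then compute
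\begin{itemize}
\item for any $z$ on the boundary of a lean cell, a vector in $\cS$ within $h^c$ of $R(z)b$;
\item a subspace $\widetilde\cU\subseteq\cS$ with $\norm{P_{\widetilde\cU}-P_\cU}\le h^c$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\eta$ be a sufficiently high constant power of $h$, and let $\ell=\lceil\log_4(1/\eta)\rceil$. Fix a lean cell $k$, and put
\[
B=M-\lambda_k,\qquad P=P_{\cZ_k},\qquad \Theta=B^*B+P .
\]
Let $x$ be a unit vector. If $\norm{P_{\cZ_k^0}x}\ge1/2$, then $\norm{Px}\ge1/2-h/10\ge s/2$. Otherwise $\norm{Bx}\ge s\sqrt3/2-h\ge s/2$. Thus $(s^2/4)I\preceq\Theta\preceq17I$.

Chebyshev iteration gives a polynomial $F$ in $\Theta$, of degree $\cO(h^{-1}\log(1/\eta))$, with $\norm{I-F\Theta}\le\eta$. Put $\Psi=FB^*$. Since $\norm{\Theta^{-1/2}B^*}\le1$, we have $\norm\Psi\le(1+\eta)\,2/s\le1/(4h)$. Every vector $x$ satisfies
\begin{equation}\label{eq:identity}
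x=FPx+\Psi Bx+e,\qquad\norm e\le\eta\norm x .
\end{equation}
Define
\[
\cS_k^j=\Span\{\Psi^iy:\ 0\le i\le j,\ y\in\Span(b)+F\cZ_k\},\qquad \cS=\sum_{k\text{ lean}}\cS_k^{2\ell}.
\]
Computing $\cS$ and $M\cS$ takes $\cO(N\mu\ell\cdot h^{-1}\log(1/\eta))$ matvecs, which is the claimed count.

\emph{Shifted systems.} Let $z$ be on the boundary of cell $k$, let $y\in\cS_k^\ell$ be a unit vector, and put $x=R(z)y$. With $\zeta=z-\lambda_k$, we have $Bx=\zeta x-y$ and $\norm{\zeta\Psi}\le1/4$. Substituting in \eqref{eq:identity} and iterating gives
\[
x=\sum_{i<\ell}(\zeta\Psi)^i(FPx-\Psi y+e)+(\zeta\Psi)^\ell x .
\]
Hence $\dist(x,\cS)\le3\eta\norm x\le3K\eta$. The minimizer of $\norm{(z-M)x'-y}$ over $x'\in\cS$ therefore has residual at most $12K\eta$, and it lies within $12K^2\eta$ of $x$. Taking $y=b$ proves the first item.

\emph{The invariant subspace.} The contour integral gives $\norm{B^i\Pi_k}\le Kh^i$ for $i\ge0$. For $x\in\range(\Pi_k)$, apply \eqref{eq:identity} successively to $x,Bx,B^2x,\dots$ to get
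\[
x=\sum_{i<\ell}\Psi^i(FPB^ix+e_i)+\Psi^\ell B^\ell x,\qquad \norm{e_i}\le\eta Kh^i\norm x .
\]
So $\dist(x,\cS_k^\ell)\le3K\eta\norm x$.

Let $Q_k$ be an orthonormal basis of $\cS_k^\ell$, and let $\Xi$ be the block row with blocks $\Pi_kQ_k$ for the lean cells $k$. Its range lies in $\cU$. For a unit vector $x\in\cU$, the vector $a$ with blocks $Q_k^*\Pi_kx$ satisfies
\[
\norm a\le K\sqrt N,\qquad \norm{x-\Xi a}\le3NK^3\eta\le1/2 .
\]
Thus $\norm{\Xi^*x}\ge1/(2K\sqrt N)$. It follows that $\range(\Xi)=\cU$, and that the nonzero singular values of $\Xi$ are at least $1/(2K\sqrt N)$.

Each column of $\Xi$ is a contour integral of $R(z)y$ with $y\in\cS_k^\ell$. The integrand is $K^2$-Lipschitz. A Riemann sum with polynomially many of the least-squares solutions above approximates the column to error $\cO(K^2\eta)$ by a vector in $\cS$. Fact~\ref{fact}(c) now gives $\widetilde\cU$.
\end{proof}

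\subsection{Gluing across rich cells}

This is the central step. It uses the resolvent only on the boundaries of lean cells.

\begin{lemma}[Gluing]\label{lem:glue}
There are a matrix $Y$ of order $n_Y\lesssim h^{-2}\log(1/h)$ and a subspace $\cV_1\subseteq\bbC^n\oplus\bbC^{n_Y}$ with the following properties.
\begin{enumerate}
\item $\norm{Y-\Lambda}\le2h$, where $\Lambda$ is diagonal and its diagonal entries are centers of rich cells.
\item $\res(M\oplus Y,\cV_1)\le2h$ and $\dist(b\oplus0,\cV_1)\le h$.
\item Using Lemma~\ref{lem:solve} with a suitable constant $c$, we can compute $Y$ and a subspace $\widetilde\cV_1\subseteq\cS\oplus\bbC^{n_Y}$ with $\norm{P_{\widetilde\cV_1}-P_{\cV_1}}\le h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\theta=h/\sqrt N$, and choose an integer $m\lesssim\log(1/h)$ with
\begin{equation}\label{eq:m}
(NK+3\sqrt{Nm})\,2^{-m}\le h\theta .
\end{equation}
Call an edge \emph{inner} if it separates two rich cells. There are at most $2N$ inner edges. On each of them, place the $m$ Gauss--Legendre nodes. For a rich cell $k$, let $\Gamma_k$ be its counterclockwise boundary with the inner edges removed. Each edge of $\Gamma_k$ also bounds a lean cell, so $\norm{R(z)}\le K$ on $\Gamma_k$.

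\emph{Three linear maps.} Let $g=(g_k)$ be a tuple of polynomials, one for each rich cell. Define
\[
Lg=\frac1{2\pi i}\sum_k\int_{\Gamma_k}g_k(z)R(z)b\,dz,\qquad
\varphi(g)=\frac1{2\pi i}\sum_k\int_{\Gamma_k}g_k(z)\,dz .
\]
Let $Dg$ be the vector of \emph{jumps}. It has one entry $g_k(\xi)-g_{k'}(\xi)$ for each node $\xi$ on each inner edge, where $k$ and $k'$ are the two adjacent cells in a fixed order. Let $Y_2$ be the diagonal matrix of the nodes. Write $zg$ for the tuple $(zg_k(z))$. Since $MR(z)=zR(z)-I$, we have
\begin{equation}\label{eq:intertwine}
MLg=L(zg)-\varphi(g)b,\qquad Y_2Dg=D(zg).
\end{equation}

Suppose now that every $g_k$ has degree less than $m$. The integral of $g_k$ around its whole cell vanishes. Hence $2\pi i\,\varphi(g)$ is a sum, over the inner edges, of the integrals of $\pm(g_k-g_{k'})$. Gauss--Legendre quadrature evaluates these integrals exactly, with positive weights summing to $h$ on each edge. By Cauchy--Schwarz,
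\begin{equation}\label{eq:jump}
|\varphi(g)|\le\frac{h\sqrt{2N}}{2\pi}\norm{Dg}\le\norm{Dg}.
\end{equation}

\emph{Truncated multiplication.} Let $w_k=(z-\lambda_k)/(2h)$, so that $|w_k|\le1/2$ on cell $k$. Identify a tuple with $g_k=\sum_{j<m}g_{kj}w_k^j$ with its coefficient vector, and give it the Euclidean norm. Let $Y_1$ multiply each $g_k$ by $z=\lambda_k+2hw_k$ and discard the term in $w_k^m$. Thus $Y_1$ is the direct sum of the matrices $\lambda_kI+2hJ_m$, where $J_m$ is a nilpotent shift. Moreover,
\[
zg=Y_1g+r,\qquad r_k=2h\,g_{k,m-1}w_k^m,\qquad |r_k|\le2^{-m}\norm g\ \text{ on cell }k .
\]
Consequently $\norm{Lr}\le NK2^{-m}\norm g$ and $\norm{Dr}\le3\sqrt{Nm}\,2^{-m}\norm g$. Put $Y=Y_1\oplus Y_2$. It has order at most $3mN$ and satisfies item 1.

\emph{The subspace.} Define
\[
Xg=(Lg,\ \theta g,\ Dg),\qquad \cV_1=(\cU\oplus0\oplus0)+\range(X).
\]
Let $\mathbf 1$ be the tuple with every $g_k=1$. It has no jumps. The paths $\Gamma_k$ and the boundaries of the lean cells add up to the boundary of $[-2,2]^2$, which encloses the spectrum of $M$. Therefore
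\[
L\mathbf 1=b-\sum_{k\text{ lean}}\Pi_kb\in b+\cU .
\]
So $(b,\theta\mathbf 1,0)\in\cV_1$, and
\begin{equation}\label{eq:close}
\dist\bigl((b,0,0),\cV_1\bigr)\le\theta\sqrt N=h .
\end{equation}

Now take any $v=(u,0,0)+Xg$ with $u\in\cU$. Its last two components show that $\norm v\ge\max\{\theta\norm g,\norm{Dg}\}$. By \eqref{eq:intertwine},
\[
(M\oplus Y)v=(Mu,0,0)+X(Y_1g)-\varphi(g)\,(b,0,0)+(Lr,0,Dr).
\]
The first two terms lie in $\cV_1$. By \eqref{eq:jump} and \eqref{eq:close}, the third is within $h\norm{Dg}$ of $\cV_1$. By \eqref{eq:m}, the fourth has norm at most $h\theta\norm g$. Hence $\dist((M\oplus Y)v,\cV_1)\le2h\norm v$, which proves item 2.

\emph{Computation.} Let $P$ be the projector onto $\cU\oplus0\oplus0$. Then $\cV_1$ is the range of the block row $[\,P,\ (I-P)X\,]$. Its two blocks have orthogonal ranges, and $\norm{(I-P)Xg}\ge\theta\norm g$. So its nonzero singular values are at least $\theta$. Also, $\norm X$ is polynomially bounded. Replace $\cU$ by $\widetilde\cU$, and replace the integrals defining $L$ by Riemann sums of the vectors from Lemma~\ref{lem:solve}. With $c$ large enough and polynomially many nodes, the block row changes by at most $h\theta/2$. Fact~\ref{fact}(c) gives item 3.
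\end{proof}

\subsection{Compressing a model}

The next lemma needs explicit access to its matrix, and we apply it only to small matrices. Its nilpotent approximation step is in the spirit of Apostol and Salinas \cite{AS}.

\begin{lemma}[Compression]\label{lem:compress}
Given $H\in\bbC^{d\times d}$ with $\norm H\le2$ and $v\in\bbC^d$, we can compute, with probability at least $0.99$, a subspace $\cV\ni v$ with $\res(H,\cV)\le5h$ and $\dim\cV\lesssim h^{-2}\log(d/h)$.
\end{lemma}

\begin{proof}
Imported Theorem~\ref{imp:bkms} gives $H+E=S\Lambda S^{-1}$ with $\norm E\le h$ and $\kappa=\cond(S)\lesssim d^{3/2}/h$. Split the eigenvalues into $\cO(h^{-2})$ groups, with group $k$ within distance $h$ of a point $\alpha_k$. Order $\Lambda$ by groups, and take a QR factorization $S=OU$. Then $O^*(H+E)O=U\Lambda U^{-1}$ is block upper triangular. Its diagonal blocks are $U_k\Lambda_kU_k^{-1}$, where the diagonal blocks $U_k$ of $U$ satisfy $\cond(U_k)\le\kappa$.

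By the polar decomposition of $U_k$, the $k$th block equals $\alpha_kI+B$, where
\[
B=WCW^{-1},\qquad \norm C\le h,\qquad I\preceq W\preceq\kappa I .
\]
Let $p=\lfloor\log_2\kappa\rfloor+1$. For $0\le i<p$, let $P_i$ be the spectral projector of $W$ for $[2^i,2^{i+1})$. Then $\norm{P_iBP_{i+j}}\le2^{1-j}h$ for $j\ge0$. For fixed $j$, these blocks have mutually orthogonal domains and mutually orthogonal ranges. Therefore
\[
\Bigl\|\sum_{j\ge0}\sum_iP_iBP_{i+j}\Bigr\|\le\sum_{j\ge0}2^{1-j}h=4h .
\]
Subtracting this sum from $B$ leaves a strictly block triangular matrix whose $p$th power is zero.

Make this change in every diagonal block. We obtain a matrix $H'$ with $\norm{H'-H}\le5h$ and $\prod_k(H'-\alpha_k)^p=0$. The Krylov subspace of $H'$ generated by $v$ is invariant under $H'$ and has dimension $\cO(ph^{-2})$. Take this as $\cV$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:finish}

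\begin{proof}
If $n\le\mu$, read $A$ with $n$ matvecs and apply Lemma~\ref{lem:compress}. Otherwise, run Lemmas~\ref{lem:classify}--\ref{lem:glue}. Since $\norm{M\oplus Y}\le2$, Fact~\ref{fact}(a) gives
\[
\res(M\oplus Y,\widetilde\cV_1)\le6h,\qquad \dist(b\oplus0,\widetilde\cV_1)\le2h .
\]
The dimension of $\widetilde\cV_1$ is polynomially bounded, and we know the action of $M\oplus Y$ on it. Apply Lemma~\ref{lem:compress} to the compression of $M\oplus Y$ to $\widetilde\cV_1$ and the projection of $b\oplus0$. This gives $\cV_2\subseteq\widetilde\cV_1$ with
\[
\dim\cV_2\lesssim h^{-2}\log(1/h),\qquad \res(M\oplus Y,\cV_2)\le11h,\qquad \dist(b\oplus0,\cV_2)\le2h .
\]

\emph{Removing the virtual coordinates.} Let $\mathcal C\subseteq\bbC^n$ be the space of first components of vectors in $\cV_2$. For $i=1,\dots,n_Y$, let $k$ be the rich cell with center $\Lambda_{ii}$, where $\Lambda$ is the matrix from Lemma~\ref{lem:glue}. Choose a unit vector $t_i\in\cZ_k$ such that, for all $j<i$,
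\[
t_i\perp\mathcal C,\qquad t_i\perp t_j,\qquad (A-\Lambda_{ii})t_i\perp(A-\Lambda_{jj})t_j .
\]
These are at most $\dim\cV_2+2n_Y\lesssim h^{-2}\log(1/h)$ linear conditions. For small $h$ this is less than $\mu=\dim\cZ_k$, so $t_i$ exists.

The matrix $T=[t_1,\dots,t_{n_Y}]$ has orthonormal columns. The columns of $AT-T\Lambda$ are orthogonal and have norm at most $8s$, so $\norm{AT-T\Lambda}\le96h$. Define $J(x\oplus y)=x+Ty$. Then $\norm J\le\sqrt2$, and $J$ is an isometry on $\cV_2$ because $\range(T)\perp\mathcal C$. Furthermore,
\[
\norm{AJ-J(M\oplus Y)}\le\norm{A-M}+\norm{AT-T\Lambda}+\norm{\Lambda-Y}\le99h .
\]
It follows that
\[
\res(A,J\cV_2)\le(99+11\sqrt2)h,\qquad \dist(b,J\cV_2)\le2\sqrt2\,h .
\]
By Fact~\ref{fact}(a,b), we can adjust $J\cV_2$ to a subspace of the same dimension that contains $b$ and has residual at most $125h$. Return an orthonormal basis $Q$ of this subspace and $H=Q^*AQ$.

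\emph{Cost.} The failure probability is at most $0.04$. Since $n>\mu>1/h$, the number of matvecs is
\[
\cO\bigl(h^{-5}\log^2(1/h)\log n+h^{-5}\log^4(1/h)\bigr)=\cO\bigl(h^{-5}\log^3(1/h)\log n\bigr).
\]
The recurrences and orthogonalizations cost $n\,\mathrm{poly}(1/h)$ operations per matvec. All remaining steps take place in the sum of $\cS$, $M\cS$, the spaces $\cZ_k$ and $A\cZ_k$, and the virtual coordinates. This space has polynomially bounded dimension, and we work in an orthonormal basis of it.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:online}]
Maintain subspaces $\{0\}=\cV_0\subseteq\cV_1\subseteq\cdots$ with projectors $P_i$. At step $i$, apply Theorem~\ref{thm:main} with accuracy $\eps/(2\sqrt p)$ to the compression of $A$ to $\cV_{i-1}^\perp$ and the projection of $b_i$, unless that projection is zero. The residual can be checked, so we repeat until the algorithm succeeds. Add the resulting subspace to $\cV_{i-1}$ to form $\cV_i$, and set $\Delta_i=-(I-P_i)A(P_i-P_{i-1})$. If necessary, alter the new diagonal block by at most $\eps/(2\sqrt p)$, as part of $\Delta_i$, to avoid the singularities of the functions.

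Each $\Delta_i$ has norm at most $\eps/\sqrt p$, and they are supported on mutually orthogonal subspaces. So $\Delta=\sum_i\Delta_i$ has norm at most $\eps$. The space $\cV_i$ contains $b_i$ and is invariant under $A+\Delta$, and the action of $A+\Delta$ on it is known at step $i$.
\end{proof}

\section{Upper bound for Hermitian matrices}\label{sec:herm}

Write $[X,Y]=XY-YX$. We use the Davis--Kahan bound: if $X$ and $Y$ are Hermitian with spectra in half-lines at distance $\delta$ from each other, then $\norm Z\le\norm{XZ-ZY}/\delta$ for every $Z$.

\begin{lemma}[Cutting a tridiagonal matrix]\label{lem:cut}
Let $T$ be a Hermitian tridiagonal matrix of order $k\ge6$ with $\norm T\le1$. There is an orthogonal projector $P$ with $Pe_1=e_1$, $Pe_k=0$ and $\norm{(I-P)TP}\lesssim1/k$.
\end{lemma}

\begin{proof}
Let $X=\diag(1/k,2/k,\dots,1)$. For any Lipschitz function $\psi$, the commutator $[\psi(X),T]$ has two nonzero diagonals and norm at most $2\operatorname{Lip}(\psi)/k$. Apply Imported Theorem~\ref{imp:ks} to $T$ and $(a/k)X$, where $a$ is a large constant. We obtain commuting Hermitian matrices $T'$ and $X'$ with $\norm{T-T'}\lesssim1/k$ and $\norm{X-X'}\le1/100$.

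Let $P'$ and $P_0$ be the spectral projectors of $X'$ and $X$ for $(-\infty,1/2]$. Then $\norm{[P',T]}\lesssim1/k$. Let $F_-$ and $F_+$ be the spectral projectors of $X$ for $(-\infty,1/3]$ and $[2/3,\infty)$. The Davis--Kahan bound gives $\norm{(I-P')F_-}\le0.06$ and $\norm{P'F_+}\le0.06$. Hence $\norm{(P'-P_0)(F_-+F_+)}\le0.12$.

Let $\phi$ equal $1$ on $[1/3,2/3]$, vanish outside $[1/6,5/6]$, and be linear in between. Put $\Phi=\phi(X)$ and
\[
P''=P_0+\Phi(P'-P_0)\Phi=\Phi P'\Phi+(I-\Phi^2)P_0 .
\]
Both $\Phi$ and $(I-\Phi^2)P_0$ are Lipschitz functions of $X$, so $\norm{[P'',T]}\lesssim1/k$. Also $P''e_1=e_1$ and $P''e_k=0$. Since $I-\Phi$ is supported on the range of $F_-+F_+$,
\[
\norm{P'-P''}=\norm{(I-\Phi)(P'-P_0)+\Phi(P'-P_0)(I-\Phi)}\le0.24 .
\]
So $P''$ has no eigenvalue in $(1/4,3/4)$. Let $P$ be its spectral projector for $[3/4,\infty)$. The Davis--Kahan bound gives $\norm{(I-P)TP}\le2\norm{[P'',T]}\lesssim1/k$.
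\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:herm}]
Run $k\asymp1/\eps$ Lanczos steps from $b$. If the process terminates, we have an exact invariant subspace. Otherwise $AQ=QT+\beta q_{k+1}e_k^*$, with $Qe_1=b$ and $T$ tridiagonal. Choose $P$ as in Lemma~\ref{lem:cut}, which requires no further matvecs. Since $Pe_k=0$, we have $AQP=QTP$. So $\cV=\range(QP)$ contains $b$ and has $\res(A,\cV)\lesssim1/k$. The Hermitian matrix
\[
\Delta=-(I-P_\cV)AP_\cV-P_\cV A(I-P_\cV)
\]
has norm $\res(A,\cV)$ and makes $\cV$ invariant.
\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{Matvecs for linear systems}

We use the reduction from adaptive algorithms to block Krylov methods, developed in \cite{Chewi,BN,DEM}, in a form that we prove directly. Lower bounds with a factor $\log n$ were previously known for top eigenvectors and low-rank approximation \cite{SER,BN}.

\begin{proof}[Proof of Theorem~\ref{thm:log}]
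Gaussian vectors and Haar matrices below are over the field in question. Put $t=\lfloor\log(n)/(50\eps)\rfloor$ and $k=t+1$. Then $t\le n^{1/3}\log n$, and $n$ is large because $\eps$ is small.

\emph{The instance.} Let $y_0,\dots,y_k$ be the extrema of $\mathrm T_k$, transplanted to $[4\eps^2,1]$. Let $\Sigma$ be diagonal with first entry $\tau=\eps/(10\sqrt n)$. Its other entries take the values $\sqrt{y_j}$, each at least $n/(2k+2)$ times. Draw independent Haar matrices $U,V$ and a Gaussian vector $g_0$, and set
\[
A=U\Sigma V^*,\qquad b=U\hat b,\qquad \hat b=e_1+\frac{g_0}{20\sqrt n}.
\]
By averaging over its random bits, we may assume that the algorithm is deterministic. Let $x$ be its output, and put $\hat x=V^*x$.

\emph{Revealing $U$ and $V$ lazily.} We keep subspaces $\mathcal L$ and $\mathcal R$ on which $U$ and $V$ have been revealed. Initially $\mathcal L=\Span(\hat b)$ and $\mathcal R=\{0\}$. Given the past, $U$ and $V$ are uniformly random isometries on the orthogonal complements.

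Consider the $i$th query, say $Av$. The matrix $V^*$ maps the direction of the component of $v$ orthogonal to $V\mathcal R$ to a uniformly random unit vector in $\mathcal R^\perp$. We generate that vector by projecting a fresh Gaussian vector $g_i$ onto $\mathcal R^\perp$ and normalizing. This enlarges $\mathcal R$ by at most $g_i$. We then reveal $U$ on $\Sigma V^*v$ and add this vector to $\mathcal L$. Queries to $A^*$ are symmetric. One more fresh vector $g_{t+1}$ reveals $V^*x$.

By induction on the number of queries,
\[
\hat x=p_0(\Sigma)\hat b+\sum_{i=1}^{t+1}p_i(\Sigma)g_i ,
\]
where the polynomials have degree at most $t$. The polynomial $p_i$ is even if $g_i$ was drawn to reveal $V$. Otherwise, and for $i=0$, it is odd. (Vectors in $\mathcal L$ have the same form with the parities reversed.) The polynomials may depend on the Gaussian vectors. Put $\tilde p_0=p_0/(20\sqrt n)$ and $\tilde p_i=p_i$ for $i\ge1$, so that
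\[
\hat x=p_0(\tau)e_1+\sum_{i=0}^{t+1}\tilde p_i(\Sigma)g_i .
\]

\emph{The first coordinate stays small.} By standard Gaussian estimates, the following events hold together with probability at least $0.9$:
\begin{itemize}
\item $\norm{g_0}\le2\sqrt n$;
\item the first row of $[g_0,\dots,g_{t+1}]$ has squared norm at most $100(t+2)$;
\item for each $j$, the rows of this matrix on which $\Sigma$ equals $\sqrt{y_j}$ form a matrix with squared least singular value at least $n/(8k+8)$.
\end{itemize}
Let $m_i=\max_j|\tilde p_i(\sqrt{y_j})|$. The third event gives
\[
\norm{\hat x}^2\ge\frac n{8k+8}\sum_im_i^2 .
\]
Lagrange interpolation at the Chebyshev extrema shows that any polynomial $q$ of degree at most $k$ satisfies
\[
|q(\tau^2)|\le\mathrm T_k\Bigl(1+\frac{8\eps^2}{1-4\eps^2}\Bigr)\max_j|q(y_j)|\le e^{5\eps k}\max_j|q(y_j)| .
\]
Write each $\tilde p_i(\sigma)$ as $q(\sigma^2)$ or $\sigma q(\sigma^2)$. We get $|\tilde p_i(\tau)|\le e^{5\eps k}m_i$, with an additional factor $\tau/(2\eps)$ in the odd case. In particular, $|p_0(\tau)|\le e^{5\eps k}m_0$. Therefore
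\[
|\hat x_1|\lesssim\sqrt k\,e^{5\eps k}\Bigl(\sum_im_i^2\Bigr)^{1/2}\lesssim\frac{k\,e^{5\eps k}}{\sqrt n}\norm{\hat x}\lesssim n^{-1/15}\log(n)\,\norm{\hat x}.
\]
For large $n$, this gives $|\hat x_1|\le\norm{\hat x}/10$.

\emph{Conclusion.} Suppose that $\norm{\Sigma\hat x-\hat b}\le\eps\norm{\hat x}$, and recall that $\norm{\hat b-e_1}\le1/10$. The first coordinate gives $0.9\le(\eps+\tau)\norm{\hat x}$, so $\eps\norm{\hat x}\ge0.8$. The remaining coordinates give $1.9\,\eps\norm{\hat x}-0.1\le\eps\norm{\hat x}$, so $\eps\norm{\hat x}\le1/9$. This is a contradiction.
\end{proof}

\subsection{The order of a model}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Let $\lambda_1,\dots,\lambda_n$ be the points of the lattice $4\eps(\mathbb Z+i\mathbb Z)$ in the unit disc, so $n\asymp\eps^{-2}$. Take $A=\diag(\lambda_j)$, and let every entry of $b$ equal $n^{-1/2}$. Let $(Q,H)$ be an $\eps$-model of order $d$, with perturbation $\Delta=(QH-AQ)Q^*$. The rational function $x(z)=Q(z-H)^{-1}Q^*b$ satisfies
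\begin{equation}\label{eq:order}
(z-A)x(z)=b+\Delta x(z).
\end{equation}
On each circle $|z-\lambda_j|=2\eps$, we have $\norm{(z-A)^{-1}}\le1/(2\eps)$. So $z-A-\Delta$ is invertible there, and
\[
\norm{x(z)}^2\le4\norm{(z-A)^{-1}b}^2=\frac4n\sum_l|z-\lambda_l|^{-2}\lesssim\log(1/\eps).
\]
At least $n-d$ of the disjoint open discs bounded by these circles contain no eigenvalue of $H$. For such a disc, the maximum principle gives $\norm{x(\lambda_j)}^2\lesssim\log(1/\eps)$. The $j$th coordinate of \eqref{eq:order} at $z=\lambda_j$ reads $e_j^*\Delta x(\lambda_j)=-n^{-1/2}$. Hence $\norm{e_j^*\Delta}^2\gtrsim1/(n\log(1/\eps))$. Since $\Delta$ has rank at most $d$,
\[
d\eps^2\ge\norm\Delta_{\rm F}^2\gtrsim\frac{n-d}{n\log(1/\eps)} .
\]
So either $d\ge n/2$ or $d\gtrsim\eps^{-2}/\log(1/\eps)$, and both cases give the claim.
\end{proof}

\end{document}
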